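\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{situation}[theorem]{Situation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbf V}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}
\title{Limits of homological and analytic torsion\\ in towers of hyperbolic $3$-manifolds}
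\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed oriented hyperbolic $3$-manifold. Along a cofinal tower of finite coverings, consider the logarithm of the order of the torsion in $H_1$ and the analytic torsion, both divided by the volume. The $L^2$-torsion suggests the limit $1/6\pi$ for each. We determine the limits which actually occur: for every $M$, they are exactly the pairs $(a,b)$ with $0\le a\le b\le 1/6\pi$. In particular, every $M$ has a cofinal tower with subexponential torsion growth, and one along which the analytic torsion does not converge to the $L^2$-torsion. The proof realizes prescribed homological boundary conditions inside finite coverings of $M$.

\smallskip
MSC-classification: 58J52 (primary); 57K32 (secondary)
\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented hyperbolic $3$-manifold. For a connected finite covering $N$ of $M$ put
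\[ T(N):=\log|\tors H_1(N;\Z)|, \]
and let $\Reg(N)$ be the covolume of $H^1(N;\Z)$ in the space of harmonic forms. We normalize the logarithmic analytic torsion $\tau(N)$ as in \cite{BD}, so that the Cheeger--M\"uller theorem reads
\[ \tau(N)=T(N)+2\log\Reg(N)-\log\vol N . \]
Its $L^2$-version equals $\vol N/6\pi$ \cite{LS,Lueck}. A tower $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ of connected finite coverings is \emph{cofinal} if every subgroup of finite index in $\pi_1M$ contains some $\pi_1M_i$. The injectivity radius of $M_i$ then tends to infinity.

One wants to know what $L^2$-invariants say about finite coverings. The index per sheet equals the $L^2$-index, by Atiyah's theorem \cite{Atiyah} and its extension to boundary value problems by Schick \cite{Schick}. Betti numbers per sheet converge to $L^2$-Betti numbers \cite[Chapter 13]{Lueck}. For torsion along cofinal towers, we give the complete answer.

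\begin{theorem}\label{main}
Let $M$ be a closed oriented hyperbolic $3$-manifold and $a,b\in\R$. A cofinal tower $(M_i)$ over $M$ with
\[ \lim_{i\to\infty}\frac{T(M_i)}{\vol M_i}=a,\qquad \lim_{i\to\infty}\frac{\tau(M_i)}{\vol M_i}=b \]
exists if and only if $0\le a\le b\le 1/6\pi$.
\end{theorem}

Thus the $L^2$-torsion splits into three parts: $a$ goes to torsion homology, $b-a$ goes to the regulator, and $1/6\pi-b$ is lost in the limit. Over every $M$, all splittings occur.

\begin{corollary}
Every such $M$ has a cofinal tower along which $T$ and $\tau$ are both $o(\vol)$. It has another one along which $\tau/\vol$ converges to the $L^2$-value while $T=o(\vol)$.
\end{corollary}
\begin{proof} Take $(a,b)=(0,0)$ and $(0,1/6\pi)$.\end{proof}

The limit $1/6\pi$ was conjectured, for various classes of towers, by Bergeron--Venkatesh \cite{BV}, L\^e \cite{Le} and L\"uck \cite{Survey}. L\^e proved $a\le1/6\pi$, and the corner $a=b=1/6\pi$ is the closed hyperbolic case of \cite[Conjecture 1(b)]{Le}. Our subject is the rest of the triangle, where approximation fails. Regulators and small eigenvalues were identified as the possible obstructions in \cite{BSV}. Brock and Dunfield \cite{BD} found homology spheres which converge to $\HH^3$ in the Benjamini--Schramm sense, but they are not a tower over a fixed manifold. Guo \cite{Guo} found cofinal towers without torsion over certain cusped manifolds made of right-angled polyhedra. Kammeyer \cite{Kammeyer} disproved the general approximation conjecture for determinants. Theorem \ref{main} needs no special geometry of $M$ and prescribes both limits.

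The main tool, Theorem \ref{realize}, is of independent interest. Cut $M$ along a quasi-Fuchsian surface. A $3$-manifold inserted into the cut imposes a boundary condition on twisted homology. The theorem says that, for suitable coefficients, a piece of a finite covering of $M$ imposes the same condition. It is a relative, homological form of the virtual domination theorems of Sun and Liu \cite{Sun,LiuSun}. We use it twice.
\begin{itemize}
\item An absorbing boundary condition creates a spectral gap. This yields a covering with an Alexander polynomial whose primitive part carries nearly all of the $L^2$-torsion (Section \ref{sec_alex}).
\item In the associated cyclic coverings, nearly all torsion lies in a subgroup with boundedly many generators. Boundedly many homological surgeries destroy it, or turn it into regulator. They can be encoded in a boundary condition which costs a negligible fraction of the volume (Sections \ref{sec_surgery} and \ref{sec_proof}).
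\end{itemize}

Our coverings are not required to be normal over $M$. We prove nothing about normal towers or congruence towers.

\begin{definition}
Constants in $O(\cdot)$ may depend on the manifolds fixed beforehand. Constants in $O_n(\cdot)$ may also depend on $n$. The product of the non-zero singular values is denoted $\det'$. A unitary representation of a group is \emph{tempered} if it extends to the reduced $C^*$-algebra. Mahler measures are logarithmic.
\end{definition}

We use the following facts freely \cite{Agol,HW,AFW}. The group $\pi_1M$ virtually embeds in a right-angled Artin group. A finitely generated subgroup with non-empty domain of discontinuity is convex cocompact, separable and a virtual retract. Some finite covering of $M$ fibers over the circle and contains a non-separating embedded quasi-Fuchsian surface.

\section{Torsion and regulators}

For a lattice $L$ in a Euclidean space, let $h(L)$ be the logarithm of its covolume in its span. Sublattices of $\Z^k$ have $h\ge0$. For an integer matrix $A$,
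\[ h(\ker A)+h(\im A)=\log{\det}'A,\qquad \log|\tors\coker A|\le h(\im A). \]
Hence for a $k$-sheeted covering of a fixed finite CW-pair, the torsion in homology and cohomology has order $e^{O(k)}$, and the lattices of cocycles have $h=O(k)$.

Triangulate $M$ and lift the triangulation to all coverings. Put $h(N):=h(Z^1(N;\Z))$. The squared covolume of the lattice $B^1(N;\Z)$ of coboundaries is the number of spanning trees. By Lyons \cite{Lyons}, normalized determinants of graph Laplacians converge to the Fuglede--Kadison determinant as the injectivity radius tends to infinity. So $h(B^1(N;\Z))/\vol N$ has a limit $h_0$. Define
\[ R(N):=h(N)-h_0\vol N . \]

\begin{lemma}\label{upper}
As the injectivity radius of the covering $N$ tends to infinity,
\[ \tau(N)=T(N)+2R(N)+o(\vol N), \]
\[ R(N)\ge -o(\vol N),\qquad \tau(N)\le\frac{\vol N}{6\pi}+o(\vol N). \]
\end{lemma}
\begin{proof}
We have $b_1:=b_1(N)=o(\vol N)$ by the L\"uck--Farber approximation theorem, see \cite{Le}. The de Rham and Poincar\'e duality isomorphisms and their inverses are bounded uniformly over all coverings. Hence
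\[ \log\Reg(N)=h(Z^1)-h(B^1)+O(b_1), \]
which is the first claim.

Let $e$ be the number of edges. Every spanning tree can be enlarged by $b_1$ edges to a set of coordinates on which a basis of $Z^1$ has a non-zero maximal minor. Such a set contains at most $\binom e{b_1}$ spanning trees. The Cauchy--Binet formula gives $2h(Z^1)\ge2h(B^1)-\log\binom e{b_1}$, and the second claim follows.

Expressing Reidemeister torsion by determinants \cite{Survey} gives
\[ \tau(N)=\log{\det}'\partial_2-\log{\det}'\partial_1-\log{\det}'\partial_3+o(\vol N). \]
After normalization, the last two determinants converge to their $L^2$-values by \cite{Lyons}, applied to the $1$-skeleton and to the dual graph. The upper limit of the first is at most its $L^2$-value \cite[Section 3]{Le}.
\end{proof}

Let $V$ be a compact triangulated $3$-manifold and $K\subset H_1(\partial V;\Q)$ a subspace. We use the same letter for its lattice of integral points. Put
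\[ T(V,K):=\log|\tors(H_1(V;\Z)/K)|, \]
\[ h(V,K):=h(\{\xi\in Z^1(V;\Z);\ \xi|_K=0\}). \]

\begin{lemma}\label{compare}
Let a covering $N$ of $M$ be cut along a closed surface into $V$ and $\tilde Y$, where $\tilde Y$ is a $k$-sheeted covering of a fixed compact manifold $Y$ immersed in $M$. Let $K$ be the kernel of $H_1(\partial V;\Q)\to H_1(\tilde Y;\Q)$. Then
\[ T(N)=T(V,K)+O(k),\qquad h(N)=h(V,K)+O(k). \]
\end{lemma}
\beg{proof}
To make $V$ and $\tilde Y$ subcomplexes we subdivide $O(k)$ simplices, in finitely many ways. The new cocycles map onto the old ones, and the kernel is spanned by the coboundaries of the new vertices. This map has a bounded section and is isometric in codimension $O(k)$. So $h(N)$ changes by $O(k)$.

The integral kernel $K'$ has index at most $|\tors H_1(\tilde Y)|$ in $K$. The group $H_1(V)/K'$ embeds in $H_1(N)$, with cokernel contained in $H_1(\tilde Y,\partial\tilde Y)$. This proves the first formula.

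The restriction $Z^1(N)\to Z^1(V)$ has kernel $Z^1(\tilde Y,\partial\tilde Y)$. Its image has index at most $|\tors H^2(\tilde Y,\partial\tilde Y)|$ in the lattice which defines $h(V,K)$. Let $F$ be the operator which extends boundary values of real cocycles of $\tilde Y$ to the interior edges with least norm. Passing to the graph of $F$ multiplies covolumes by a factor between $1$ and $\det(1+F^*F)^{1/2}$. The latter number is at most the covolume of $Z^1(\tilde Y;\Z)$. All three contributions are $e^{O(k)}$.
\end{proof}

\section{Boundary conditions in finite coverings}

\begin{situation}
Let $S\subset M$ be a closed embedded oriented surface whose components are quasi-Fuchsian. Let $Z$ be a compact connected oriented $3$-manifold with boundary $S\sqcup-S$, and let $\hat Z$ be obtained by identifying the two copies of $S$. Fix a group $\Pi$, an element $t\in\Pi$ and a map $f:\hat Z\to B\Pi$. For a right $\Q\Pi$-module $W$ write
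\[ K(Z;W):=\ker\bigl(H_1(\partial Z;W)\to H_1(Z;W)\bigr). \]
\end{situation}

\begin{theorem}\label{realize}
There are a finite covering $M'$ of $M$ containing a homeomorphic lift of $S$, and a map $f':M'\to B\Pi$ equal to $f$ on $S$, with the following properties. The manifold $Y$ obtained by cutting $M'$ along $S$ is connected, $f'_*\pi_1Y\supset f_*\pi_1Z$, and
\[ K(Z;W)\subset K(Y;W) \]
whenever $1-t$ is invertible on $W$.
\end{theorem}

As in \cite{Sun,LiuSun}, we replace $2$-handles by nearly geodesic surfaces. Write $G=\pi_1M\subset PSL_2\C$. For a loxodromic element $c$, choose a coordinate $w$ on the sphere with $c(w)=e^{\ell}w$, $\RE\ell>0$. Define the $c$-invariant sectors
\[ \Sigma(\theta,\eta):=\{e^{r\ell+i\vartheta};\ r\in\R,\ |\vartheta-\theta|<\eta\}. \]

\begin{lemma}\label{surface}
For $\eta>0$ there are $\epsilon,R_0>0$ such that the following holds. If $c\in G$ satisfies $R:=\RE\ell\ge R_0$ and $|\IM\ell|\le\epsilon/R$, then for every $\theta$ it is a primitive element of a closed orientable quasi-Fuchsian surface group $J\subset G$ whose two limit arcs from $0$ to $\infty$ lie in $\Sigma(\theta,\eta)$ and $\Sigma(\theta+\pi,\eta)$.
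\end{lemma}
\begin{proof}
We use the following theorem of Kahn and Markovic \cite[Theorems 1.3, 2.1 and 2.2]{KM}. Let $\epsilon$ be below a universal constant and $R$ large. Suppose a representation of a closed panted surface has all complex half lengths within $\epsilon$ of $R/2$ and all reduced twists within $\epsilon/R$ of $1$. Then it is quasiconformally conjugate to a Fuchsian representation with the \emph{perfect} parameters $(R/2,1)$. The dilatation tends to $1$ with $\epsilon$, independently of the surface.

By \cite[Theorem 2.10(2)]{LM}, there is a finite family of pants in $M$ with such half lengths, in which $c$ occurs as a cuff and the feet on every cuff are $\epsilon/R$-equidistributed. Doubling and matching \cite[Section 3]{KM} assembles all of them into closed surfaces as above, with $\epsilon$ increased by a bounded factor. Choose a component with a foot on $c$ which is $\epsilon/R$-close to the normal vector pointing to $e^{i\theta}$. Let $J$ be its group. We show that each limit arc lies in a thin sector.

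First suppose that $\ell$ is real. Take finite coverings of the surface induced by coverings of the dual graph with girth greater than $3j$. Keep the parameters within combinatorial distance $j$ on one side of $c$, and make all others perfect. Normalize the conjugating map to be the identity on the limit points of the nearby pants on the perfect side. As $j\to\infty$, a subsequence converges to a quasiconformal map which fixes the negative real axis pointwise and takes the positive axis to a scalar multiple of our arc. By compactness and scaling, such a map changes arguments arbitrarily little if its dilatation is close enough to $1$.

In general, vary the half length of $c$ in a disc of universal radius about $R/2$. The groups remain quasi-Fuchsian, so the limit points move holomorphically and injectively. Normalize a third limit point to be $1$. Every other one then moves in $\C\setminus\{0,1\}$, whose hyperbolic density is at least a constant times $|w|^{-1}(1+|\log|w||)^{-1}$. By the Schwarz lemma, making $\ell$ real changes $\log w$ by $O(R|\IM\ell|)=O(\epsilon)$ for limit points with $|\log|w||\le2R$. This range contains a fundamental domain of $c$, so the real case gives the claim.

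The two sectors are nearly opposite, since the dilatation is close to $1$. The foot points to a square root of the product of the two endpoints of an adjacent cuff. These lie on the same arc, so the direction of the sectors is close to $\theta$ modulo $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
\emph{Step 1: a diagram of circular arcs.} Let $U_0\cong S\times[-1,1]$ be the disjoint union of the compact Kleinian manifolds of the components of $S$. Its boundary has a complex projective structure. Build $\hat Z$ from $U_0$ by attaching $1$-handles, which gives a manifold $U_1$, then $2$-handles along disjoint curves $\gamma_j$, and then $3$-handles.

Shrink the feet of the $1$-handles to points $p_e,p_{\bar e}\in\partial U_0$. The $\gamma_j$ become systems of arcs. We may assume that the arcs at each foot have distinct tangent directions, and that each handle matches these by an orientation reversing isometry.

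Approximate the arcs by $C^1$-chains of short circular arcs with the same end tangents, so that each $\gamma_j$ has a positive even number of joints. Pair the joints by disjoint chords in the core of the $2$-handle. Thicken the chords to new $1$-handles, which subdivides the $2$-handle. At a joint the two directions are opposite, so the matching condition holds again. Now every arc $\alpha$ is circular.

Let $w_\alpha$ be a M\"obius coordinate taking $\alpha$ to $(0,\infty)$. For some $\eta_0>0$, the lenses $|\arg w_\alpha|<2\eta_0$ embed disjointly in $\partial U_0$ and stay away from the other feet. This persists under small motions of the feet.

\emph{Step 2: the $1$-handles.} Lift the feet to the sphere. Choose M\"obius coordinates $u_e$ vanishing at $p_e$, in which the matching of directions is complex conjugation. Let $L$ be large. By exponential mixing of the frame flow \cite{Moore}, we can perturb the coordinates by $\delta=e^{-c_0L}$ and find $g_e\in G$ with
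\[ u_{\bar e}\circ g_e=e^{-L}/u_e . \]
Here $0<c_0\le1/2$ depends only on $M$. Move the arcs with their endpoints. By Klein combination along the circles $|u_e|=e^{-L/2}$, the group $P_1=\pi_1U_1$ embeds in $G$ with Kleinian manifold $U_1$.

Let $c_j\in P_1$ represent $\gamma_j$, with $c_j(w)=e^{\ell_j}w$. For consecutive arcs $\alpha,\alpha'$ of the invariant lift of $\gamma_j$ we have $u_e=a/(w_\alpha-b)$ and $u_{\bar e}=a'w_{\alpha'}/(1-b'w_{\alpha'})$. Thus
\[ \frac1{w_{\alpha'}}-b'=\frac{\kappa}{w_\alpha-b},\qquad \kappa=aa'e^L . \]
Here $b,b'$ are bounded, $|\kappa|\asymp e^L$, and $\arg\kappa=O(\delta)$ by the matching condition.

The fixed points of $c_j$ lie beyond the two neighbours of $\alpha$, so they satisfy $|w_\alpha|\gtrsim e^L$ and $|w_\alpha|\lesssim e^{-L}$. Between the two circles met by $\alpha$ we have $e^{-L/2}\lesssim|w_\alpha|\lesssim e^{L/2}$. There, $w=\lambda_\alpha w_\alpha(1+O(\delta))$, with constants satisfying $\lambda_{\alpha'}=\lambda_\alpha\kappa(1+O(\delta))$. Consequently
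\[ \RE\ell_j\asymp L,\qquad \IM\ell_j=O(\delta). \]
Moreover, a sector $\Sigma_j=\Sigma(\theta_j,\eta_0)$ is contained in the union of the truncated lenses along the lift. So the $\Sigma_j$ lie in the domain of discontinuity of $P_1$ and project to disjoint embedded annuli around the $\gamma_j$. Fix $L$ so large that Lemma \ref{surface} applies to all $c_j$ with $\eta=\eta_0/5$.

\emph{Step 3: the $2$-handles.} Fix $j$ and write $c=c_j$. For a direction $\theta$ take $J$ from the lemma. Pass to a subgroup of finite index in which $c$ is simple and non-separating, and distinct translates of its axis are at distance at least $d$. Cutting along $c$ gives a subgroup $Q$ with boundary elements $c$ and $ucu^{-1}$, where $u\in J$. These are homologous in $Q$. Choose the side so that the limit set of $Q$ lies in the closures of $\Sigma(\theta,\eta)$ and $u\Sigma(\theta+\pi,\eta)$.

Assign to the two boundary axes the exteriors of $\Sigma(\theta,2\eta)$ and $u\Sigma(\theta+\pi,2\eta)$, and extend $Q$-equivariantly. For large $d$ these domains are pairwise disjoint. Indeed, in the coordinate of one boundary axis, the endpoints of another lie in the $\eta$-sector, and its domain lies within relative distance $O(e^{-d}/\eta)$ of them.

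Do this for $\theta'=\theta_j-\eta_0/2$ and $\theta''=\theta_j+\eta_0/2$. We get $Q'_j,u'$ and $Q''_j,u''$, with second boundary elements $c'_j$ and $c''_j$. Amalgamate all $Q'_j$ and $Q''_j$ with $P_1$ along $\gen{c_j}$, and add stable letters with
\[ h_jc''_jh_j^{-1}=c'_j . \]
Call the result $P$. It maps to $G$ by $h_j\mapsto u'u''^{-1}$.

We assign Jordan domains equivariantly to the oriented edges of the Bass--Serre tree, with complementary domains for opposite edges. The edges from $P_1$ to $Q'_j$ and $Q''_j$ get $\Sigma(\theta',2\eta)$ and $\Sigma(\theta'',2\eta)$. The edge from $Q'_j$ to $h_jQ''_j$ gets $u'\Sigma(\theta''+\pi,2\eta)$. At each vertex the outgoing domains are disjoint. Hence domains are nested along geodesics of the tree.

Choose a small disc which misses its non-trivial $P_1$-translates and all $P_1$-translates of the $\Sigma_j$. Every element of $P\setminus P_1$ moves it into one of these sectors. So $P$ embeds in $G$ with non-empty domain of discontinuity.

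\emph{Step 4: the covering.} The $\gamma_j$ miss $S$. So the splitting of $P_1$ along $S$ extends to a splitting of $P$, whose vertex group $P^\circ$ is $\pi_1(U_1\setminus S)$ with the $Q'_j,Q''_j,h_j$ attached.

This is the splitting defined by the embedded surface $S\subset\HH^3/P$. To see it, note that the edges of both trees are the $P$-translates of the limit circles of $S$. It suffices to check that they separate each other in the same way. For circles belonging to $P_1$ this holds by definition. Any other circle lies in the closure of a $P_1$-translate of a sector $\Sigma_j$. That sector is connected and misses the circles of $P_1$. So it lies on the same side of each as the lift of $\gamma_j$ which it contains, as required.

By separability and virtual retraction, a large neighbourhood $U$ of the convex core of $P$ embeds in a finite covering $M'$ which retracts onto it. Map $U$ to $B\Pi$ by $f$ on $U_1$, trivially on all $Q'_j,Q''_j$, and by $h_j\mapsto t$. This defines $f'$.

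For $v\in W$ we have in $H_1(P^\circ;W)$
\[ v\otimes c_j=v\otimes c'_j=vt\otimes c''_j=vt\otimes c_j . \]
If $1-t$ is invertible, all classes $v\otimes c_j$ vanish. Then $H_1(U_1\setminus S;W)\to H_1(Y;W)$ factors through $H_1(Z;W)$.
\end{proof}

We use the theorem in the following form. Let $E\subset Z^0$ be the exterior of a framed link indexed by a set $I$. Here $Z^0$ is as $Z$ above, except that it may be disconnected if every component meets the link. Assume $f$ is constant on the boundary tori, whose meridians and longitudes we call $m_i,l_i$. Let $s=F+F^*$, where $F$ is a matrix over $\Z\Pi$ indexed by $I\sqcup I'$. We call the indices in $I'$ \emph{auxiliary}, and put
\[ K_s(W):=\Bigl\{\sum_{i\in I}\bigl(v_i\otimes m_i+(vs)_i\otimes l_i\bigr);\ v\in W^{I\sqcup I'},\ (vs)|_{I'}=0\Bigr\}. \]

\begin{corollary}\label{matrix}
There are $Y$ and $f'$ as in Theorem \ref{realize} such that $K(Y;W)$ contains the kernel of
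\[ H_1(\partial Z^0;W)\to H_1(E;W)/K_s(W) \]
whenever $1-t$ is invertible on $W$. The group $f'_*\pi_1Y$ can be required to contain any given finite subset of $\Pi$.
\end{corollary}
\begin{proof}
Map a connected sum of copies of $S^1\times S^2$ to $B\Pi$ so that the image contains all relevant elements. Take in it a trivial link indexed by $I\sqcup I'$. For each term $\pm g$ of $F_{ij}$, clasp the components $i$ and $j$ along a path representing $g$. The immersed spanning discs show that, for suitable framings, longitudes and meridians satisfy $\lambda_i=\sum_js_{ij}\mu_j$ in the twisted homology of the exterior. Fill in the auxiliary tori so as to kill their longitudes. Glue the other tori to $E$ by $\lambda_i=-m_i$ and $\mu_i=l_i$. In the resulting manifold $K_s(W)$ maps to zero. Apply Theorem \ref{realize}.
\end{proof}

\section{Tempered coefficients}

\begin{lemma}\label{gap}
Let $V$ be obtained by cutting a closed hyperbolic $3$-manifold along a connected non-separating quasi-Fuchsian surface. Then $H_2(V;\sigma)=0$ for every tempered representation $\sigma$ of $\pi_1V$.
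\end{lemma}
\begin{proof}
We use a cone construction in the spirit of Pansu \cite{Pansu}. Let $X$ be a $2$-dimensional simplicial spine of $V$. It suffices to prove $\|c\|\le C\|\partial c\|$ in the $\ell^2$-norm for finite $2$-chains $c$ on $\tilde X$. The group $\pi_1V$ is convex cocompact and not cocompact. By Sullivan \cite{Sullivan}, a ball of radius $r$ about an orbit point contains $O(e^{\delta r})$ orbit points, for some $\delta<2$.

Map $\tilde X$ equivariantly, by straight simplices, to the $1$-neighbourhood of the convex hull. This map $\phi$ is a proper homotopy equivalence. For the $2$-simplices $x$ we can therefore choose, equivariantly, compactly supported closed $2$-forms $\omega_x$ and finitely supported $1$-cochains $\beta_x$ with
\[ c(x)=\int_{\phi(c)}\omega_x-\beta_x(\partial c). \]
Let $D_e$ be the geodesic cone from a fixed point over the edge $\phi(e)$. By Stokes' theorem,
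\[ c(x)=\sum_e(\partial c)(e)\Bigl(\int_{D_e}\omega_x-\beta_x(e)\Bigr). \]
The matrix $\beta$ is bounded on $\ell^2$. Split the matrix of integrals according to the integer part $r$ of the distance between $\phi(x)$ and $\phi(e)$. The entries of the $r$-th part are $O(e^{-r})$, by the area of the tail of $D_e$. There are $O(1)$ non-zero entries for each $e$ and $O(e^{\delta r})$ for each $x$. By Schur's test its norm is $O(e^{-r+\delta r/2})$, which is summable.
\end{proof}

Strongly convergent unitary representations of $\pi_1M$ were found by Magee and Thomas \cite{MT}. We need them inside permutation representations. The idea of approximating an amalgam through separability is taken from \cite{GKMP}, and the norm estimate is of Haagerup type, compare \cite{RX}.

\begin{lemma}\label{strong}
Let $\Gamma$ virtually embed in a right-angled Artin group. There are finite $\Gamma$-sets $\Omega_j$ and subrepresentations $W_j\subset\Q^{\Omega_j}$ with $\dim W_j/|\Omega_j|\to1$ and
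\[ \limsup_j\|x\|_{W_j\otimes\C}\le\|x\|_{\ell^2\Gamma} \]
for all matrices $x$ over $\C\Gamma$.
\end{lemma}
\begin{proof}
It suffices to consider $x\in\C\Gamma$, since $*$-homomorphisms are completely contractive. Free groups have the property by Bordenave--Collins \cite{BC}, with $W_j$ the complement of the constants. It passes to subgroups and, by inducing representations, to overgroups of finite index.

It also passes from $A$ to $A\times F$ for $F$ free of finite rank. Exactness of $C^*_rF$ gives the norm bound for $W_j\otimes\ell^2F$, and for fixed $j$ we then approximate $F$.

A right-angled Artin group has the form $G=F(A/C)\rtimes A$. Here $A$ has one generator less, $C$ is a retract of $A$, and $F(\cdot)$ denotes the free group. Write $C$ as a decreasing intersection of subgroups $C_i$ of finite index in $A$. The quotients $G_i=F(A/C_i)\rtimes A$ are virtually direct products, so they have the property by induction. It remains to show that $\limsup\|x\|_{\ell^2G_i}\le\|x\|_{\ell^2G}$.

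Write elements of $G$ as $av$, with $a\in A$ and $v$ a reduced word. Their length and last letter are those of $v$. For a letter $y$, let $R_y$ send $g$ to $gy$ if this increases the length, and to zero otherwise. These partial isometries have orthogonal ranges. So $\Phi(B)=\sum_yR_yBR_y^*$ is a contraction on the bounded operators of $\ell^2G$.

Let $x$ be supported in length at most $d$. The $(g,g')$-entry of $x_0:=x-\Phi(x)$ is zero if $g$ and $g'$ end in the same letter, and is $x(gg'^{-1})$ otherwise. So $x_0$ records the factorizations without cancellation of the elements in the support of $x$. Entrywise, $x=\sum_{r\ge0}\Phi^r(x_0)$. Split $x_0$ into at most $(d+1)^2$ blocks according to the lengths of $g$ and $g'$. The iterates of one block have orthogonal domains and orthogonal ranges. Hence
\[ \tfrac12\|x_0\|\le\|x\|\le(d+1)^2\|x_0\| . \]
The same holds in $G_i$. Only finitely many letters occur when the support of $x$ and its inverse are written in the form $va$. Once these letters remain distinct in $A/C_i$, the matrix $x_0$ is the same for $G_i$ and $G$, up to zero rows and columns. Then $\|x\|_{\ell^2G_i}\le2(d+1)^2\|x\|_{\ell^2G}$. Apply this to $(x^*x)^k$, take $2k$-th roots, and let $k\to\infty$.
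\end{proof}

\section{Large Alexander polynomials}\label{sec_alex}

For $\psi\in H^1(N;\Z)$, consider the order of the torsion submodule of $H_1(N;\Q[z^{\pm1}])$. Normalize it to be a \emph{primitive} integer polynomial, that is, one with coprime coefficients. Let $\mu(N,\psi)$ be its Mahler measure.

\begin{theorem}\label{alex}
For $\epsilon>0$ there are a connected finite covering $N$ of $M$ and a primitive non-fibered class $\psi\in H^1(N;\Z)$ with
\[ \mu(N,\psi)\ge(1/6\pi-\epsilon)\vol N . \]
\end{theorem}

\begin{situation}
After passing to a covering, $M$ has a fibered class $\chi$ and a connected non-separating embedded quasi-Fuchsian surface $S$. Put $C=\pi_1S$. Let $M_n$ be the $n$-fold cyclic covering dual to $S$, let $\Gamma=\pi_1M_n$, and let $V$ be $M_n$ cut along one lift of $S$.

As $S$ is not a virtual fiber, there is a knot $x\subset S\times[0,1]$ with $\chi(x)\ne0$. Replace its neighbourhood $S^1\times D^2$ by the product of $S^1$ with a one-holed torus, and call the result $Z^0$. A generator of the new handle gives a surjection $\pi_1Z^0\to C\times\gen t$. Choose a framed link with $k$ components which normally generates the kernel, and let $E$ be its exterior.

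Enlarge the cellular chain complex of $E$ over $\Z[C\times\gen t]$ as follows. For each boundary torus, add a $2$-cell with boundary $m_j+sl_j$, where $s$ is a scalar variable, and a $3$-cell whose boundary is the torus. Call the result $B(s)$. Gluing it to the chain complex of $V$ gives a complex $D(s)$ over $\Z[\Gamma\times\gen t][s]$ of Euler characteristic zero. Note that $D(0)$ is the complex of $N^0=V\cup Z^0$.
\end{situation}

For unitary coefficients we write $\tau=\log\det\partial_2-\log\det\partial_1-\log\det\partial_3$, using $\det'$ or the Fuglede--Kadison determinant. In the next lemma, $t$ acts by a scalar $\zeta\ne1$ of modulus one, and $i=\sqrt{-1}$.

\begin{lemma}\label{absorb}
The Laplacians $\Delta_0,\Delta_1,\Delta_3$ of $D(i)$ are invertible over $C^*_r\Gamma$, and
\[ \tau(D(i);\ell^2\Gamma)\ge\vol M_n/6\pi . \]
\end{lemma}
\begin{proof}
A positive matrix over $C^*_r\Gamma$ which is not invertible has a kernel in some tempered representation $\sigma$. So for the first claim we prove vanishing theorems for all such $\sigma$. Since $\zeta\ne1$, we have $H^0=0$. By duality $H_3(V\cup E,\partial)=0$, so $\partial_3$ is injective.

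For $\xi\in H^1(V\cup E;\sigma)$, the Hermitian cup square of $\xi$ vanishes on the boundary. This says that $\sum_j\langle\xi(m_j),\xi(l_j)\rangle$ is real. Hence
\begin{equation}\label{green}
\sum_j\|\xi(m_j)+i\xi(l_j)\|^2=\sum_j\bigl(\|\xi(m_j)\|^2+\|\xi(l_j)\|^2\bigr).
\end{equation}
A class in $H^1(D(i);\sigma)$ therefore extends to $N^0$ and vanishes on the link. Its restriction to $Z^0$ then comes from $H^1(C\times\gen t;\sigma)$. This group is zero, because the central element $t$ acts by $\zeta$. So the class comes from $H^1(V,\partial V;\sigma)\cong H_2(V;\sigma)$, which is zero by Lemma \ref{gap}.

Now take $\sigma=\ell^2\Gamma$. Only the middle differential depends on $s$. View it as a map from the orthogonal complement of the $1$-coboundaries to the $2$-cocycles:
\[ d_s\xi=\bigl(d\xi,\ (\xi(m_j)+s\xi(l_j))_j\bigr). \]
These spaces have the same von Neumann dimension, and $d_i$ is bounded below. So $d_i$ is invertible. The operator $d_0d_i^{-1}$ is block triangular. One diagonal block is the identity, and the other is a contraction by \eqref{green}. Hence $\tau(D(i);\ell^2\Gamma)\ge\tau(D(0);\ell^2\Gamma)$.

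Finally, $N^0$ and $M_n$ differ by exchanging two products with a circle which has infinite order in $\Gamma$. Such products are $L^2$-acyclic with torsion zero, as one sees cell by cell. By the sum formula \cite[Chapter 3]{Lueck}, $D(0)$ is $L^2$-acyclic with torsion $\vol M_n/6\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alex}]
Apply Corollary \ref{matrix} with $\Pi=(C\times\gen t\times\gen w)*\Z$ and the scalar matrix $w+w^{-1}$, requiring $f'_*\pi_1Y=\Pi$. The manifold $Y$ does not depend on $n$. The union $V\cup Y$ covers $M$, and its fundamental group maps onto $(\Gamma\times\gen t\times\gen w)*\Z$. The last free factor will act trivially on all coefficients.

Fix $n$ and a prime $p$. Let $W=W_j\otimes I_p$. Here $W_j\subset\Q^\Omega$ is given by Lemma \ref{strong}, and $t$ acts by a generator on the augmentation ideal $I_p\subset\Q[\Z/p]$. Twist $W$ by the character $u^\chi$.

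For every $u\in\C^*$ the map $\partial_1$ is onto and $\partial_3$ is injective, since $1-t$ is invertible. So the Reidemeister torsion of $D(s)$ is a polynomial $P(s,u)\in\Q[s,u^{\pm1}]$. Up to a unit, it is the determinant of a square presentation matrix of $H_1$. Its degree in $s$ is at most $k\dim W$.

By the product formula, $P(0,u)$ is the torsion of $M_n$ times $\det(u^{\chi(x)}x-1)^2$. Since $\chi$ is fibered, the lowest coefficient of $P(0,u)$ is $\pm1$. Therefore the primitive multiple of $P$ is $cP$ with $|c|\ge1$.

The algebra $C^*_r\Gamma$ has a unique trace \cite{Harpe}, so the normalized characters of the $W_j$ converge to it. By Lemmas \ref{strong} and \ref{absorb}, the spectra of $\Delta_0,\Delta_1,\Delta_3$ stay away from zero for large $j$. Thus their normalized determinants converge. This is uniform in $|u|=1$ by compactness, and the limit does not depend on $u$. The squared torsion is $\det\Delta_1/(\det\Delta_0^2\det\Delta_3)$. So for large $j$,
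\[ \log|P(i,u)|\ge\dim W\cdot(\vol M_n/6\pi-1)\qquad(|u|=1). \]

If $w+w^{-1}-r$ has Mahler measure $\nu$, then $|i-r|\le1+2e^\nu\le3e^\nu$. Factor $P$ as a polynomial in $s$. It follows that the primitive polynomial $cP(w+w^{-1},u)$ has Mahler measure at least $\dim W\cdot(\vol M_n/6\pi-O(1))$. Substitute $u=z$ and $w=z^A$, with $A$ large. The result $P_A(z)$ is still primitive, and it satisfies the same bound by the Boyd--Lawton theorem \cite{Lawton}.

The substitution defines a class $\psi$ on $V\cup Y$. It factors through the above free product, so its Alexander module has positive rank. Hence $\psi$ is not fibered, and neither is its pullback to a finite covering.

Now use coefficients $W[z^{\pm1}]$, with $s=z^A+z^{-A}$. Let $K_B$ and $K_Y$ be the kernels of the maps from $H_1(\partial V)$ to $H_1(B)$ and $H_1(Y)$. Then $K_B\subset K_Y$. By Poincar\'e duality, $K_Y$ has half the rank of $H_1(\partial V)$, and $H_1(V)$ has at least this rank. But $H_1(V)/K_B$ embeds in the torsion module $H_1(D)$. So $K_B$ and $K_Y$ have the same rank.

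The cokernel of that embedding is a torsion submodule of $H_1(B,\partial V)$. The quotient $K_Y/K_B$ is a torsion submodule of $H_1(B)$. And $H_1(V)/K_Y$ embeds in $H_1(V\cup Y)$. Hence $P_A$ divides the product of the orders of the torsion submodules of
\[ H_1(V\cup Y),\qquad H_1(B),\qquad H_1(B,\partial V). \]
This remains true if we replace $W$ by the permutation module of $\Omega\times\Z/p$, of which it is a summand. The last two orders then divide non-zero minors of matrices over $\Z[z^{\pm1}]$ with $O(p|\Omega|)$ rows of bounded $\ell^1$-norm. So their primitive parts have Mahler measure $O(p|\Omega|)$.

For the covering $N$ of $V\cup Y$ with fiber $\Omega\times\Z/p$ we obtain
\[ \mu(N,\psi)\ge(p-1)\dim W_j\cdot\frac{n\vol M}{6\pi}-O(p|\Omega|), \]
\[ \vol N=p|\Omega|\,(n\vol M+O(1)). \]
Choose $n$ and $p$ large, and then $j$. Both quantities are additive over components, so one component has the required ratio. Dividing $\psi$ by an integer does not change $\mu$.
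\end{proof}

\section{Homological surgery}\label{sec_surgery}

\begin{situation}\label{sit}
Let $N$ be a finite covering of $M$, let $\psi$ be a primitive non-fibered class, and put $\mu=\mu(N,\psi)$. Represent $\psi$ by an incompressible surface $S$. Its components are quasi-Fuchsian. Let $N_d$ be the $d$-fold cyclic covering, and let $V_n$ be $N_n$ cut along one lift of $S$.

Let $E$ be the exterior of a framed link in $S\times[0,1]$ which represents a basis of $H_1(S)$. Both $H_1(S\sqcup-S)$ and the first homology of the boundary tori map onto $H_1(E)$. By counting ranks, both maps are isomorphisms. So meridians and longitudes give a symplectic basis of $H_1(S\sqcup-S)$.

For $d=nq$, take eight copies of $N_d$ and cut each along every $n$-th lift of $S$. The result $\VV$ consists of $8q$ copies of $V_n$. The lattice $H_1(\partial\VV)$ has a symplectic basis $m_i,l_i$, made of one basis for each cut. We fix the sign of the intersection form by $\omega(m_i,l_i)=1$. For a symmetric integer matrix $s$, possibly with auxiliary indices, $K_s:=K_s(\Q)$ is a Lagrangian subspace. In particular, $K_0$ is spanned by the $m_i$ and undoes the cuts.
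\end{situation}

\begin{proposition}\label{surgery}
There is a constant $k_0$, depending only on $N$ and $S$, with the following property. For each $n$ there are arbitrarily large $q$ such that $T(N_d)\ge d\mu-O_n(1)$, and symmetric integer matrices $s',s''$ such that
\begin{align*}
T(\VV,K_{s'})&=T(\VV,K_0)-8d\mu, & h(\VV,K_{s'})&=h(\VV,K_0),\\
T(\VV,K_{s''})&=T(\VV,K_0)-8d\mu, & h(\VV,K_{s''})&=h(\VV,K_0)+4d\mu,
\end{align*}
all up to $O_n(\log q)$. Both matrices have zero diagonal, absolute row sums at most $k_0$, and at most $k_0q$ auxiliary indices.
\end{proposition}
\begin{proof}
Put $G=\tors(H_1(\VV)/K_0)=(\tors H_1(N_d))^8$. It carries the non-degenerate linking form $\lambda$. Call a class \emph{visible} if it comes from the cut surfaces, that is, from the span of the $l_i$. If $e$ is the exponent of $\tors H_1(V_n,\partial V_n)$, then all of $eG$ is visible.

\emph{Step 1: a large subgroup with few generators.} Let $\mathcal H$ be the integral first homology of the infinite cyclic covering. Take the primitive invariant factors of the torsion of $\mathcal H\otimes\Q$ and delete their cyclotomic factors. This gives polynomials $f_j$ whose product $f$ has Mahler measure $\mu$. The module $A=\bigoplus\Z[z^{\pm1}]/(f_j)$ has no $\Z$-torsion, so after scaling generators it embeds in $\mathcal H$.

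The finite group $A/(z^d-1)$ has order $|\prod_{\zeta^d=1}f(\zeta)|$. It has at most $\deg f$ generators, because no $f_j$ vanishes modulo a prime. Let $G'$ be its image in $\mathcal H/(z^d-1)\subset H_1(N_d)$.

The kernel of the map to $G'$ is a quotient of the kernel of $z^d-1$ on $\mathcal H/A$. As $\mathcal H/A$ is Noetherian, all these kernels are killed by one polynomial $z^{d_0}-1$. So the kernel of the map to $G'$ is killed by the resultant of $f$ and $z^{d_0}-1$, and has bounded order.

The subgroup $G'$ is visible. Indeed, modulo the homology of every $n$-th lift of $S$, the module $\mathcal H$ embeds in $H_1(V_n,\partial V_n)\otimes\Z[z^{\pm n}]$. There every primitive polynomial in $z^n$ acts injectively, and $f$ divides such a polynomial.

Now we use Zarhin's trick \cite{Zarhin}. Write $|G'|-1$ as a sum of four squares. Quaternion multiplication gives an integer $4\times4$ matrix $Q$ with $Q^TQ=(|G'|-1)\cdot1$. Then
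\[ H:=\{(x,Qx);\ x\in G'^4\}\subset G \]
is visible and isotropic for $\lambda$. It has order $|G'|^4$ and at most $4\deg f$ generators.

\emph{Step 2: small representatives.} Let $K_\VV$ be the kernel of $H_1(\partial\VV)\to H_1(\VV)$. The relations among the $l_i$ in $H_1(\VV)/K_0$ are the projections of $K_\VV$ along $K_0$. They are generated by the translates of finitely many vectors, each supported on two consecutive cuts. A vector representing a torsion class is a rational combination of these. Subtracting integer parts, we see that every visible element of $G$ has a representative
\[ x=\sum_ia_il_i,\qquad a_i=O_n(1). \]

The projection of $K_\VV$ is block circulant, with a Laurent polynomial symbol independent of $q$. Consider the finitely many points $v\ne1$ of the unit circle at which its rank drops, or which are $n$-th powers of roots of $f$. By Dirichlet's theorem there is a sequence $q\to\infty$ with $v^{q-1}\to1$ for all of them. Along this sequence $|v^q-1|$ is bounded below. Consequently
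\[ \log|G'|=d\mu+O_n(1), \]
and the non-zero singular values of the projection are at least $q^{-O_n(1)}$.

So each $x$ as above is the projection of some $\hat x\in K_\VV\otimes\Q$ of norm $q^{O_n(1)}$. Extend $\omega(\hat x,\cdot)$ to a rational cocycle $\xi_x$ on $\VV$, again of norm $q^{O_n(1)}$. Then $\xi_x(m_i)=-a_i$. Modulo $\Z$, the restriction of $\xi_x$ to $G$ is $\lambda(x,\cdot)$, with the appropriate sign convention for $\lambda$.

\emph{Step 3: the effect of surgery.} Take boundedly many such vectors $x_\nu=\sum_ia_{\nu i}l_i$, $1\le\nu\le r$. The matrix $\Lambda_{\nu\nu'}=\xi_{x_\nu}(x_{\nu'})$ is symmetric, since $K_\VV$, $K_0$ and the span of the $l_i$ are isotropic. Let $B$ be a symmetric integer matrix with entries $q^{O_n(1)}$. Consider
\[ s=\begin{pmatrix}0&a^T\\a&B\end{pmatrix} \]
with $r$ auxiliary indices. Let $e_\nu$ be the basis of $\Z^r$, and put
\[ P_0=(H_1(\VV)\oplus\Z^r)\Big/\Bigl\langle m_i+\sum_\nu a_{\nu i}e_\nu\Bigr\rangle, \]
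\[ \rho_\nu=x_\nu+\sum_{\nu'}B_{\nu\nu'}e_{\nu'},\qquad P=P_0/\gen{\rho_1,\dots,\rho_r}. \]
The image of $H_1(\VV)$ in $P$ is its quotient by a sublattice of finite index in $K_s$. This index, and the order of the torsion of the cokernel, are bounded by a minor of $(a\ B)$. Thus
\[ T(\VV,K_s)=\log|\tors P|+O_n(\log q). \]

The cocycles $\xi_{x_\nu}$ and the identity of $\Z^r$ define a homomorphism $\theta:P_0\to\Q^r$. It takes the $\rho_\nu$ to the rows of $\Lambda+B$. The preimage $P_1\subset P_0$ of $G$ contains $\Z^r$ with index $|G|$, and $P_0/P_1$ is free. The rational cocycles vanishing on $K_s$ are those which extend to $P$. These are the sums
\[ \xi+\sum_\nu y_\nu\xi_{x_\nu}\qquad\text{with}\quad\xi|_{K_0}=0,\quad(\Lambda+B)y=0. \]
We need two cases.

(i) If $\Lambda+B$ is invertible, then $|\tors P|=|G|\,|\det(\Lambda+B)|$, and the lattice of cocycles is unchanged.

(ii) Suppose $\Lambda+B=0$, and let $H'\subset G$ be generated by the $x_\nu$. The torsion of $P_1$ is the kernel of $\theta|_{P_1}$, and it maps isomorphically to $H'^\perp$. Hence $\tors P=H'^\perp/H'$, which has order $|G|/|H'|^2$.

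Still in case (ii), apply $\xi\mapsto-\sum_i\xi(m_i)l_i$ to the integral cocycles vanishing on $K_s$. The kernel is the lattice for $K_0$. The image consists of the integral vectors $x$ in the rational span of the $x_\nu$ whose class in $G$ is zero. Indeed, $\xi_x$ can be made integral by adding a cocycle vanishing on $K_0$ exactly if $\lambda(x,\cdot)=0$. The image has rank at most $r$ and covolume $|H'|e^{O_n(\log q)}$. Our map and a right inverse have norm $q^{O_n(1)}$. Therefore
\[ h(\VV,K_s)=h(\VV,K_0)+\log|H'|+O_n(\log q). \]

\emph{Step 4: the choices.} Write $H=\bigoplus\Z/d_\nu$, and let $x_\nu$ be twice a small representative of the $\nu$-th generator. Since $H$ is isotropic, their matrix $\Lambda$ has even integer entries. Taking $B=-\Lambda$ gives case (ii) with $H'=2H$, which has bounded index in $H$. This yields the formulas for $s''$.

For $s'$, choose elements of $G$ whose linking numbers with the generators of $H$ are $\delta_{\nu\nu'}/d_\nu$. Add small representatives of their $e$-fold multiples to the list of the $x_\nu$. There is an integer matrix $B$, with even diagonal and entries $q^{O_n(1)}$, such that
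\[ \Lambda+B=\begin{pmatrix}0&\Delta\\\Delta&*\end{pmatrix},\qquad \Delta=\operatorname{diag}(2e/d_\nu). \]
This is case (i), with $\log|\det(\Lambda+B)|=-2\log|H|+O_n(1)$.

\emph{Step 5: making the matrix sparse.} Since $B$ has even diagonal, the quadratic form of $s$ is $2\sum_\nu y_\nu L_\nu(v,y)$ with integral linear forms $L_\nu$. The coefficients of the $v_i$ are $O_n(1)$, and those of the $y_\nu$ are $q^{O_n(1)}$.

Compute $L_\nu$ as follows; this grouping is a standard device for addition chains. First add up the variables $v_i$ which have the same coefficient. Then multiply the $O_n(1)$ sums, and the variables $y$, by their coefficients using repeated doubling, and add the results. In total this takes $O(q)+O_n(\log q)$ additions and subtractions. The first constant does \emph{not} depend on $n$, because $r\le8\deg f$. By inserting copying steps, we arrange that each value is used at most twice.

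For each step $\gamma=\gamma'\pm\gamma''$ introduce auxiliary variables $\gamma,\hat\gamma$ and the term $2\hat\gamma(\gamma-\gamma'\mp\gamma'')$, and likewise for copying steps. Replace $L_\nu$ by its output variable. The new symmetric matrix has zero diagonal and bounded absolute row sums. For large $q$ it has $O(q)$ auxiliary indices. Its block on the new variables is invertible, because the computation is triangular, and the Schur complement is $s$. So it defines the same subspace $K_s$.
\end{proof}

\section{Proof of the main theorem}\label{sec_proof}

\begin{proposition}\label{assemble}
In Situation \ref{sit}, let $\alpha,\beta\ge0$ with $\alpha+\beta\le1$, and let $\epsilon>0$. There are $d$ with $T(N_d)/d\ge\mu-\epsilon$ and a connected covering $N'$ of $N$, of finite degree $d'$, such that
\[ \Bigl|\frac{T(N')}{d'}-\frac{T(N_d)}d+(\alpha+\beta)\mu\Bigr|<\epsilon,\qquad
\Bigl|\frac{R(N')}{d'}-\frac{R(N_d)}d-\frac{\beta\mu}2\Bigr|<\epsilon . \]
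\end{proposition}
\begin{proof}
\emph{Step 1: a universal piece.} Let $\mathcal J$ consist of the components of the link in $S\times[0,1]$ and of $k_0$ auxiliary indices. Let $\Pi$ be the product of a free group with $\gen t$. Define a $\mathcal J\times\mathcal J$ matrix $F$ over $\Z\Pi$, each of whose entries is a sum of $2k_0$ differences $g-g'$. All these $g,g'$ are distinct free generators, and there is one further generator $g_0$. Apply Corollary \ref{matrix} to $S\subset N$, to $E$ with the constant map, and to
\[ \begin{pmatrix}0&1&0\\1&0&t-1\\0&t^{-1}-1&(1-t^{-1})F+(1-t)F^*\end{pmatrix}, \]
where the last two blocks are auxiliary. We obtain a manifold $Y$, whose monodromy we require to contain $g_0$. It does not depend on $n$ or $q$. If $1-t$ is invertible, eliminating the last two blocks leaves
\begin{equation}\label{universal}
(1-t)^{-1}F+\bigl((1-t)^{-1}F\bigr)^* .
\end{equation}

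\emph{Step 2: the covering.} We may assume that $\alpha,\beta$ are rational. Let $\VV_X$ be a disjoint union of copies of $\VV$, where $X$ denotes its set of cuts. Use $s'$ on a fraction $\alpha$ of the copies, $s''$ on a fraction $\beta$, and $0$ on the rest. Padding the direct sum with zero auxiliary rows and columns gives a matrix $s=F_0+F_0^T$ indexed by $X\times\mathcal J$, with $F_0$ triangular.

By K\"onig's edge colouring theorem, each $X\times X$ block of $F_0$ is a sum of $2k_0$ matrices of the form $\pm$(partial permutation). Let $p$ be a prime, and let $t$ act on $X\times\Z/p$ by translation. Extend a given partial permutation to a permutation $g$ of $X$. Let $g'$ equal $gt$ over the original domain and $g$ elsewhere. On $W=\Q^X\otimes I_p$, the operator $(1-t)^{-1}(g-g')$ is the given partial permutation. Exchanging $g$ and $g'$ changes the sign.

So we can let $\Pi$ act on $X\times\Z/p$ in such a way that \eqref{universal} acts on $W^{\mathcal J}$ as $s\otimes1$. Let $g_0$ act as a single cycle commuting with $t$. The corresponding covering $\tilde Y$ of $Y$ is connected and has $k=p|X|$ sheets. Insert it into the cuts of $\VV_X\times\Z/p$. The result $N'$ is a connected covering of $N$ of degree $d'=k(n+O(1))$.

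\emph{Step 3: the estimates.} Let $K$ be the kernel of $H_1(\partial\tilde Y;\Q)\to H_1(\tilde Y;\Q)$. It splits under the action of $t$, and each part is half-dimensional. By Corollary \ref{matrix} therefore
\[ K=K^{\rm inv}\oplus(K_s\otimes I_p). \]
The corresponding splitting of $\Z[\Z/p]$ has index $p$, and both summands have covolume $\sqrt p$. Splitting the lattices of cycles, relations and cocycles thus changes $T$ and $h$ by $O_n(|X|\log p)$. The invariant part contributes a further $O_n(|X|)$, by Lemma \ref{compare} applied to $N'/\gen t$. Applying that lemma to $N'$, we get
\[ T(N')=(p-1)\,T(\VV_X,K_s)+O(k)+O_n(|X|\log p), \]
and the same formula for $h$. The lemma also gives $T(\VV,K_0)=8T(N_d)+O(q)$ and $h(\VV,K_0)=8h(N_d)+O(q)$.

Insert Proposition \ref{surgery} and divide by $d'$. Both expressions in the statement are
\[ O(1/n)+O_n(\log q/q)+O_n(\log p/p). \]
Choose $n$ large, and then $q$ and $p$.
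\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequalities are necessary by Lemma \ref{upper}.

Conversely, let $0\le a\le b\le1/6\pi$. Suppose $M_{i-1}$ has been constructed, and put $\epsilon=1/i$. Choose a covering of $M_{i-1}$ whose group lies in every subgroup of index at most $i$ of $\pi_1M$. Make its injectivity radius so large that the errors in Lemma \ref{upper} are at most $\epsilon\vol$ for all its coverings. Theorem \ref{alex} gives a further covering $N$ and a class $\psi$ with $\mu\ge(1/6\pi-\epsilon)\vol N$.

Apply Proposition \ref{assemble} with $\alpha=1-6\pi b$ and $\beta=6\pi(b-a)$. Since $T(N_d)\ge d(\mu-\epsilon)$, Lemma \ref{upper} forces
\[ \frac{\mu}{\vol N}=\frac1{6\pi}+O(\epsilon),\qquad\frac{T(N_d)}{\vol N_d}=\frac1{6\pi}+O(\epsilon),\qquad\frac{R(N_d)}{\vol N_d}=O(\epsilon), \]
with constants depending only on $M$. Hence $M_i:=N'$ satisfies
\[ \frac{T(M_i)}{\vol M_i}=a+O(\epsilon),\qquad\frac{2R(M_i)}{\vol M_i}=b-a+O(\epsilon). \]
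The tower $(M_i)$ is cofinal, and $\tau(M_i)/\vol M_i\to b$ by Lemma \ref{upper}.
\end{proof}

\end{document}
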